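# Periodic solutions of completely resonant wave equations: every nonlinearity, and almost every period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_{tt}-u_{xx}+f(x,u)=0$ on $(0,\pi)$ with Dirichlet conditions, where $f=O(u^2)$ is analytic in $u$. For *every* $f\not\equiv0$ we construct small time-periodic solutions for a set of frequencies of one-sided density one at $\omega=1$. This removes the genericity and nondegeneracy assumptions of Berti and Bolle. Unless $f$ is both odd in $u$ and of zero mean in $x$, we also obtain infinitely many $T$-periodic solutions for *almost every* $T>0$.

## 1. Introduction

Consider
$$u_{tt}-u_{xx}+f(x,u)=0,\qquad u(t,0)=u(t,\pi)=0, \tag{1}$$
under the hypothesis of [BB2]:

**(H)** $f(x,u)=\sum_{k\ge p}a_k(x)u^k$, where $p\ge2$, $a_p\not\equiv0$, the $a_k\in H^1(0,\pi)$ are real, and $\sum_k\|a_k\|_{H^1}\varrho^k<\infty$ for some $\varrho>0$.

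A *solution* always means a real classical solution in $C^\infty(\mathbb R;C^2[0,\pi])$.

### Previous results

Rabinowitz [Ra] treated periods that are rational multiples of $\pi$, for monotone superlinear $f$. Bambusi–Paleari [BP] and Berti–Bolle [BB1] found small solutions for a null set of irrational frequencies. Sets of positive measure are known in the following cases.

* Gentile, Mastropietro and Procesi [GMP] treat odd $f=au^3+O(u^5)$.
* Berti and Bolle announced in [BB2] a set of frequencies of one-sided density one at $\omega=1$, for $a_p$ in an open dense set. Their paper [BB3] proves this conclusion when the zeroth-order bifurcation equation has a nondegenerate solution. They verify that condition for $a_2u^2+O(u^4)$, and for $a_3(x)u^3+O(u^4)$ with $\int a_3\neq0$.
* Baldi and Berti [BaB] verify it for $a_2u^2+a_3(x)u^3+O(u^4)$ with $(a_2,\int a_3)\ne(0,0)$, and for $a_4u^4+O(u^5)$ under symmetry conditions on $a_5,a_6,a_7$.
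* Berti and Bolle [BB4] dispense with nondegeneracy, but their result is again generic. It holds for almost every value of finitely many parameters inserted in the higher-order terms.

The extensions to finitely differentiable $f$ [BB5] and to $\mathbb S^3$ [Si] also rely on nondegeneracy. I know of no earlier density-one result even for $f=u^5$ or $f=u^6$.

### New results

Let $\mathbb V$ be the space of finite-energy solutions of the linear equation ($f=0$). Put $E(v)=\frac1{2\pi^2}\int_0^{2\pi}\!\int_0^\pi v_t^2\,dx\,dt$.

**Theorem 1 (every nonlinearity).** *Let $f$ satisfy (H). There are an integer $q$ with $p+1\le q\le2p$, and a nonzero homogeneous polynomial $\mathcal G$ of degree $q$ on $\mathbb V$, with the following property. Let $\varsigma=\pm1$ be any sign such that $\varsigma\mathcal G$ takes a positive value. Then there is a Borel set $\mathcal C\subset(0,1)$ with*
$$\operatorname{meas}\big((0,\eta)\setminus\mathcal C\big)=O(\eta^{11/10})\qquad(\eta\to0)$$
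*such that, for every $\varepsilon\in\mathcal C$, equation (1) has a nonstationary solution $u_\varepsilon$ of period $2\pi/\omega$, where $\omega^2=1+\varsigma\varepsilon$.*

*As $\varepsilon\to0$ in $\mathcal C$, the functions $\varepsilon^{-1/(q-2)}u_\varepsilon(t/\omega,x)$ approach, in the uniform norm, a compact set of nonzero critical points of $E-\varsigma\mathcal G$.*

The polynomial $\mathcal G$ is defined in §8. If $v\mapsto\iint a_pv^{p+1}$ is not identically zero on $\mathbb V$, then $\mathcal G$ is a positive multiple of it, as in [BB2].

**Theorem 2 (almost every period).** *Let $f$ satisfy (H). Assume that $a_k\not\equiv0$ for some even $k$, or that $\int_0^\pi a_k\ne0$ for some odd $k$. Then for almost every $T>0$, equation (1) has a sequence of nonstationary $T$-periodic solutions tending uniformly to $0$. In particular, this holds for every nonzero analytic $f=f(u)=O(u^2)$.*

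"Almost every" cannot be replaced by "every". If $T/\pi$ is badly approximable, the wave operator has a bounded inverse on $T$-periodic $L^2$ functions, so $0$ is an isolated solution in $L^\infty$.

In Theorem 2, $T$ need not be the minimal period. For $f=\pm u^3$, Theorem 2 can also be deduced from [BB3] by scaling and the density argument of §8. In the nondegenerate case, [BB3] gives analyticity in time and a smooth curve through the solutions. These two properties are not claimed here.

### Method

We reduce to the Fourier modes with small divisors, which form a lacunary sequence of finite blocks. We add these blocks one at a time, *without requiring the linearized operator to be invertible on them*.

Up to a very small error, the action is invariant under time translation of the last block alone. The Smith–Borel inequality for this circle action shows that a nontrivial Conley index survives each step. The isolating neighbourhoods come from a quantitative Sard theorem for the kinetic energy.

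Several ingredients have known origins. Controlling the derivative of the action with respect to a parameter is the idea of Struwe's monotonicity trick [St], and is used for (1) in [BB4]. Our Sard estimate follows Yomdin's method [Yo]. The separation of singular sites and the role of the mean potential come from [CW, BB3].

## 2. A persistence theorem

### Notation

Let $X$ be the Banach algebra of complex functions $u=\sum_{l\in\mathbb Z}u_l(x)e^{\mathrm ilt}$, with $u_l\in C[0,\pi]$ and $\|u\|=\sum_l\|u_l\|_\infty<\infty$. Put
$$\langle u,v\rangle=\pi^{-2}\int_0^{2\pi}\!\!\int_0^\pi uv\,dx\,dt,\qquad |u|^2=\langle u,\bar u\rangle,\qquad E(u)=\tfrac12\langle u_t,u_t\rangle .$$
Gradients refer to this product. Let $P_N$ be the projection onto time frequencies $|l|\le N$, let $P_N^\perp=1-P_N$, and let $\tau_su=u(\cdot+s,\cdot)$. We write $f(u)$ for $f(x,u)$, $f'=\partial_uf$, and $F=\int_0^uf$.

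After rescaling time, solutions of period $2\pi/\Omega$ are zeros of
$$\mathcal F_\lambda(u)=\mathcal L_\lambda u-f(u),\qquad \mathcal L_\lambda=-\lambda\partial_t^2+\partial_x^2,\qquad\lambda=\Omega^2 .$$
The domain consists of those $u\in X$ for which each $u_l$ is $C^2$ and vanishes at $0,\pi$, and $\mathcal L_\lambda u\in X$. The map $\mathcal F_\lambda$ is the gradient of
$$\Phi_\lambda(u)=\tfrac12\langle\mathcal L_\lambda u,u\rangle-\langle F(u),1\rangle,\qquad\text{and}\qquad\partial_\lambda\Phi_\lambda=E .$$
We often omit the subscript $\lambda$.

The modes $e_{lj}=e^{\mathrm ilt}\sin jx$ ($l\in\mathbb Z$, $j\ge1$) are orthonormal eigenfunctions of $\mathcal L$, with eigenvalues $\mu_{lj}=\lambda l^2-j^2$. A multiplier $e_{lj}\mapsto\gamma_{lj}e_{lj}$ has norm at most $2\sup_l\sum_j|\gamma_{lj}|$ on $X$. Factoring $\mu_{lj}$ gives
$$\sum_{j:\ |j-\Omega|l||\ge1/2}|\mu_{lj}|^{-1}\le C(1+\Omega|l|)^{-1/2}. \tag{2}$$

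### Parameters

In §§2–6, the constants $C$, a small constant $\theta_*$ and a large constant $K_*$ depend only on $f$. Fix an integer $n\ge1$, a sign $\varsigma$, and positive numbers $\eta,\theta,R$ and $K_0=e^{\Lambda_0}\ge K_*$ such that
$$\begin{gathered}4\eta\le\theta\le\theta_*,\qquad \eta\le R\le\theta_*,\qquad \eta\ge\Lambda_0^{-3},\qquad\theta/\eta\le\Lambda_0^{3/2},\\ \|f'(u)\|\le\theta/10\quad\text{whenever }\|u\|\le20R.\end{gathered} \tag{P}$$
Let $J=\{\lambda:\eta\le\varsigma(\lambda-n^2)\le2\eta\}$.

### Reduction

For $\lambda\in J$, call $(l,j)$ *resonant* if $|\mu_{lj}|\le\theta$, and *basic* if $j=n|l|$. There is at most one resonant mode for each $l$, and none for $l=0$.

Let $Z\subset X$ be the closed span of the resonant modes. On $Z$, $\|\cdot\|$ is the $\ell^1$ norm of the coefficients. Let $\Pi$ be the orthogonal projection onto $Z$. Let $G$ be the multiplier equal to $0$ on resonant modes and to $\mu_{lj}^{-1}$ elsewhere. Then $\|\Pi\|\le2$, and $\|G\|\le3/\theta$ by (2).

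For $z\in Z$ with $\|z\|<10R$, the contraction principle solves $u=z+Gf(u)$. The solution $U(z)$ is holomorphic in $z$, commutes with time translations, and satisfies $\|U(z)\|\le2\|z\|$. Put
$$\Psi(z)=\Phi(U(z)),\qquad\mathcal R(z)=\mathcal F(U(z))=\mathcal Lz-\Pi f(U(z))=\nabla\Psi(z).$$
For each of the maps $Q=U,\ \mathcal R,\ f\circ U$ we have
$$\|Q\|\le\tfrac12,\quad\|dQ\|\le2,\quad\|d^2Q\|\le C\Lambda_0^3;\qquad\text{also}\quad\|d\mathcal R\|\le1,\quad|\Psi|\le1. \tag{3}$$
Let $Z_0$ be the span of the resonant basic modes, and let $\mathcal D_0=\{v\in Z_0\text{ real}:|v_t|\le R/2\}$.

We say that **(MP)** holds at level $c\ge\eta^4$ if there is a $C^2$ function $I$ on the real space $Z_0$ such that:

* $I=\varsigma\Psi$ near $\mathcal D_0$, and $I\to-\infty$ at infinity;
* for some $v^*$ with $I(v^*)\le0$, $c$ is the infimum of $\max I$ over paths from $0$ to $v^*$;
* $|\nabla I(v)|\ge\eta^4$ whenever $|v_t|\ge R/2$ and $I(v)\le2c$.

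**Theorem 3.** *Assume (P). There is a Borel set $J_*\subset J$ with*
$$\operatorname{meas}(J\setminus J_*)\le C\eta\big(\theta\Lambda_0/n+\Lambda_0^{-1/2}\big) \tag{4}$$
*and the following property. If $\lambda\in J_*$ and (MP) holds at level $c$, then $\mathcal F_\lambda(u)=0$ has a solution $u=U(z)$ with*
$$\|u\|\le3R,\qquad\operatorname{dist}_X(z,\mathcal D_0)\le K_0^{-1},\qquad|\varsigma\Psi(z)-c|\le K_0^{-1}.$$

Since $K_0^{-1}<\eta^4$, we have $z\neq0$, so $u$ is nonstationary. Sections 3–6 prove Theorem 3.

For a scale $K\ge K_0$ we always write
$$\Lambda=\log K,\qquad B=\exp(\Lambda^{9/10}),\qquad r=r(K),\quad\text{where } r(y)=\exp(-(\log y)^2).$$
Any fixed power of one of the quantities $\Lambda,B,K,r^{-1}$ is negligible compared with the next one. We use this, and $\theta^{-1},R^{-1}\le\Lambda^3$, without comment.

## 3. The resonant modes

Call $\lambda\in J$ *good* if the following hold.

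* **(A1)** Every nonbasic resonant mode with $l\ge1$ has $l\ge K_0$ and $|\mu_{lj}|\ge\theta(\log l)^{-3/2}$.
* **(A2)** Any two such modes with $l'<l$ satisfy $|\mu_{lj}-\mu_{l'j'}|\ge(\log l)^{-4}$.
* **(A3)** There are infinitely many resonant modes.

Assume (A1). Together with (P), it gives
$$|\mu_{lj}|\ge\theta\Lambda^{-3/2}\qquad\text{for all }|l|\le K,\ j\geq 1,\ K\ge K_0. \tag{5}$$
If $l\geq1$ and $|\mu_{lj}|\le3\theta$, then $|\Omega l-j|\le3\theta/l$. For two nonproportional such pairs with $l'\le l$, it follows that
$$1\le|lj'-l'j|\le6\theta\, l/l'.$$
Also $\mu_{ml,mj}=m^2\mu_{lj}$. Hence, for $1\le N\le K$,
$$\#\{(l,j):|l|\le N,\ |\mu_{lj}|\le3\theta\}\le C\Lambda^{3/4}\log(2N). \tag{6}$$
Moreover, the resonant modes split into *blocks* $\{(\pm mk_i,mj_i):1\le m\le m_i\}$, $i=0,1,\dots$. Block $0$ is the basic one, and
$$k_0=1,\quad m_0\le\Lambda_0^{3/4},\quad k_1\ge K_0,\quad m_i\le(\log k_i)^{3/4}\ \ (i\ge1),\quad m_ik_i\le6\theta k_{i+1}. \tag{7}$$

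**Lemma 4.** *The good $\lambda$ form a Borel set whose complement in $J$ satisfies the bound (4).*

*Proof.* If a nonbasic $(l,j)$ with $l\ge1$ is resonant for some $\lambda\in J$, then $nl\,|j-nl|\le2\eta l^2+\theta$. Hence $1\le|j-nl|\le4\eta l/n$, and there are at most $8\eta l/n$ such $j$. The set $\{\lambda:|\mu_{lj}|\le s\}$ has length $2s/l^2$. Thus (A1) fails on a set of measure at most
$$\frac{16\eta\theta}{n}\Big(\sum_{l<K_0}\frac1l+\sum_{l\ge K_0}\frac1{l(\log l)^{3/2}}\Big)\le\frac{C\eta\theta\Lambda_0}n .$$

Now fix a nonbasic $(l,j)$, and consider the $\lambda$ satisfying (A1) for which it is resonant. Let $\lambda_*$ be one of them. If $(l',j')$ with $1\le l'<l$ is resonant for any of them, then $|\mu_{l'j'}(\lambda_*)|\le3\theta$. By (6) there are at most $C(\log l)^{7/4}$ such pairs. By (7),
$$\partial_\lambda(\mu_{lj}-\mu_{l'j'})=l^2-l'^2\ge l^2(\log l)^{-3/4}.$$
So (A2) removes further measure at most $C\eta\sum_{l\ge K_0}l^{-1}(\log l)^{-3/2}\le C\eta\Lambda_0^{-1/2}$.

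Finally, (A3) holds unless $\Omega$ is badly approximable, which is a null condition. ∎

Fix a good $\lambda$. Let $Z_i$ be the span of block $i$, let $Z^\nu=Z_0\oplus\dots\oplus Z_\nu$, and let $r_i=r(k_i)$ for $i\ge1$. By (7), $r_{i+1}\le r_i/k_{i+1}$. Define
$$\mathcal B=\Big\{z=\sum z_i\text{ real}:\ z_0\in\mathcal D_0,\ \ |\partial_tz_i|\le2r_i\ \ (i\ge1)\Big\}.$$
Cauchy–Schwarz gives $\|z_i\|\le2|\partial_tz_i|/k_i$. So $\mathcal B$ is compact in $Z$, and on $\mathcal B$
$$\|z_0\|\le R,\qquad\sum_{j\ge i}\|z_j\|\le5r_i/k_i\quad(i\geq 1),\qquad\|z\|\le\tfrac32R. \tag{8}$$

**Lemma 5.** *(a) For $z\in\mathcal B$ we have $\|U(z)\|\le3R$, $\|\partial_tU(z)\|\le\Lambda_0^2$, and*
$$\|P_N^\perp U(z)\|\le r(N^{1/4})\qquad(N\ge\Lambda_0^2).$$
*In particular $\|\partial_tP^\perp_{K^{20}}U(z)\|\le r(K)^{24}$ for $K\ge K_0$.*

*(b) Let $i\ge1$, $K=k_i$, $\sigma=100\Lambda^2/K$ and $z'\in\mathcal B\cap Z^{i-1}$. Then $\|\tau_sz'\|\le3R$ for $|\operatorname{Im}s|\le\sigma$. For $Q$ as in (3), and $h\in Z$ with time frequencies $|l|\ge K$,*
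$$\|P_{K/2}^\perp Q(z')\|\le r^{50},\quad\|\partial_tP_{K/2}^\perp Q(z')\|\le Kr^{50},\quad\|P_{K/2}\,dQ(z')h\|\le4r^{50}\|h\| .$$

*Proof.* Suppose $\zeta\in Z$ is a trigonometric polynomial with $\|\tau_s\zeta\|\le3R$ on a strip $|\operatorname{Im}s|\le\sigma$. The identities $\tau_sQ(\zeta)=Q(\tau_s\zeta)$ and $\tau_s\,dQ(\zeta)e_{kj}=e^{\mathrm iks}dQ(\tau_s\zeta)e_{kj}$ extend to this strip, coefficient by coefficient. Taking $s=\pm\mathrm i\sigma$ gives
$$\sum_le^{\sigma|l|}\|Q(\zeta)_l\|_\infty\le1,\qquad\sum_le^{\sigma|l-k|}\|(dQ(\zeta)e_{kj})_l\|_\infty\le4. \tag{9}$$

(a) Apply (9) to $\zeta=P_{\sqrt N}z$, with strip width $(\log2)/\sqrt N$. A block containing a frequency above $\sqrt N$ is nonbasic and has $k_i\ge N^{1/3}$. Hence
$$\|P_N^\perp U(z)\|\le2^{-\sqrt N}+2\|z-\zeta\|\le2^{-\sqrt N}+r(N^{1/3})\le r(N^{1/4}).$$
The derivative bounds follow by summing over $N$.

(b) For $1\le j<i$ put $\kappa=m_jk_j\le k_j^2$. Since $(\log y)^2/\sqrt y$ decreases for large $y$,
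$$\sigma\kappa\le100(\log\kappa)^2\sqrt{\kappa/K}\le400\sqrt{6\theta}\,(\log k_j)^2\le\tfrac12(\log k_j)^2 .$$
Also $\sigma m_0\le\log2$. So $\|\tau_sz'\|\le2R+\sum_{j\geq1}r_j^{1/2}\le3R$. Now use (9) and $e^{-\sigma K/2}=r^{50}$. ∎

## 4. A quantitative Sard estimate

**Lemma 6.** *Let $g(s,\xi)$ be a real polynomial of degree at most $d$ on $\mathbb R\times\mathbb R^m$, where $d\ge2$ and $m\ge1$. For $\rho>0$, the set*
$$W=\{(s,\partial_sg(s,\xi)):\ |s|\le1,\ |\xi|\le1,\ |\nabla_\xi g(s,\xi)|\le\rho\}$$
*has area at most $d^{Cm}\rho$, and each fibre $W_s$ has at most $d^{Cm}$ components.*

*For fixed $s$, the set $\{g(s,\xi):|\xi|\le1,\ |\nabla_\xi g|\le\rho\}$ has length at most $d^{Cm}\rho$ and at most $d^{Cm}$ components. The constant $C$ is absolute.*

*Proof.* Say a semialgebraic set has complexity at most $\kappa$ if it is described by at most $\kappa$ polynomials of degree at most $\kappa$. We use two standard facts [BPR, Chapters 7 and 14].

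* If a subset of $\mathbb R^{m+5}$ is defined by at most ten polynomial relations of degree at most $2d$, then its projection to $\mathbb R^5$ has complexity at most $d^{Cm}$.
* In bounded dimension, Boolean operations and projections increase complexity at most polynomially. The number of connected components is polynomially bounded in the complexity.

These facts give the bound on the components of $W_s$.

For $(s,e)\in W$, let $Y_{s,e}$ be the compact set of all $\xi$ with $|\xi|\le1$, $|\nabla_\xi g|\le\rho$ and $\partial_sg=e$. Its support function is differentiable almost everywhere. So for almost every $\alpha\in\mathbb R^m$, the form $\alpha\cdot\xi$ has a unique maximizer on $Y_{s,e}$.

By Fubini's theorem we can fix $\alpha$ so that the maximizer $\xi(s,e)$ is unique for almost every $(s,e)\in W$. This function is semialgebraic, hence $C^2$ on an open subset $W'$ of full measure in $W$. Put $\zeta(s,e)=\nabla_\xi g(s,\xi(s,e))$.

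On $W'$ we have $d[g(s,\xi(s,e))]=e\,ds+\sum\zeta_i\,d\xi_i$. Therefore $ds\wedge de=\sum d\zeta_i\wedge d\xi_i$, and
$$\operatorname{area}W\le\sum_{i=1}^m\int_{W'}\Big|\det\frac{\partial(\xi_i,\zeta_i)}{\partial(s,e)}\Big|\,ds\,de .$$

For fixed $i$, the set of all $(s,\partial_sg,\alpha\cdot\xi,\xi_i,\partial_{\xi_i}g)$ with $|s|,|\xi|\le1$ and $|\nabla_\xi g|\le\rho$ has complexity at most $d^{Cm}$. Keep the points whose third coordinate is maximal given the first two, and then drop that coordinate. The resulting set has complexity at most $d^{Cm}$, and over $W'$ it is the graph of $(\xi_i,\zeta_i)$.

So every point has at most $d^{Cm}$ isolated preimages in $W'$ under $(\xi_i,\zeta_i)$. Preimages at which the Jacobian is nonzero are isolated, and the image lies in $[-1,1]\times[-\rho,\rho]$. The area formula now gives the area bound.

For the last assertion, apply what we have proved to $(s',\xi)\mapsto s'g(s,\xi)$. The set in question is the fibre over $s'=1$, and it is contained in every fibre over $[-1,1]$. ∎

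Fix $K\ge K_0$ and put $L=\Lambda^{100}$. For $1\le N\le K^{20}$ and $r^{100}\le\rho\le K^{-1}$, let $\mathcal A(N,\rho)$ be the set of pairs $(\lambda,u)$ such that $\lambda$ is good, $u=P_Nu$ is real and in the domain, and
$$\|u\|\le3R,\qquad\|u_t\|\le\Lambda^2,\qquad\|P_N\mathcal F_\lambda(u)\|\le\rho .$$
Such pairs satisfy $\|\mathcal L_\lambda u\|\le1$. To produce them we use the inequality
$$\|P_N\mathcal F(P_Nu)\|\le\|P_N\mathcal F(u)\|+\|P_N^\perp u\|\qquad(\|u\|\le3R). \tag{10}$$

Given $(\lambda_*,u_*)\in\mathcal A(N,\rho)$, let $V=f'(u_*)$, and let $M$ be its mean in $(t,x)$. Call a resonant mode for $\lambda_*$ *singular* if $|l|\le L$ or $|\mu_{lj}-M|\le\Lambda^{-5}$. By (A2),
$$\text{at most one pair }(\pm l,j)\text{ with }L<|l|\le K^{20}\text{ is singular.} \tag{11}$$
By (6), there are therefore at most $\Lambda^{4/5}$ singular modes with $|l|\le K^{20}$.

**Lemma 7.** *Let $P$ be the projection that keeps a given set of time frequencies and then deletes the singular modes. Then $P(\mathcal L_{\lambda_*}-V)$ is invertible on $PX$, with inverse of norm at most $\Lambda^6$.*

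*Proof.* Write $\Omega=\sqrt{\lambda_*}$. We first show that every resonant $e=e_{kj}$ with $|k|>L$ satisfies
$$\|GVe\|+\|\Pi Ve-Me\|\le\Lambda^{-10}. \tag{12}$$
Since $\|V_t\|\le C\Lambda^2$, the part $P^\perp_{\Lambda^{20}}V$ contributes $O(\Lambda^{-15})$.

For $0<|l|\le\Lambda^{20}$, (5) gives $\operatorname{dist}(\Omega l,\mathbb Z)\ge\Lambda^{-25}/\Omega$. On the other hand $\operatorname{dist}(\Omega k,\mathbb Z)\le1/(\Omega L)$. Hence $|\mu_{k+l,j'}|\ge\Lambda^{70}$ for all $j'$. These components of $V$ thus contribute nothing to $\Pi Ve$. By (2), they and the time mean $V_0$ contribute $O(L^{-1/2})$ to $GVe$.

Finally, $\Pi V_0e-Me=-\big(\pi^{-1}\int_0^\pi V_0\cos2jx\,dx\big)e$. We have
$$|\partial_xu_*|^2=\lambda_*|\partial_tu_*|^2-\langle\mathcal Lu_*,u_*\rangle\le C\Omega^2\Lambda^4 .$$
So (H) gives $\|\partial_xV_0\|_{L^1}\le C\Omega\Lambda^2$, and the integral is $O(\Omega\Lambda^2/j)=O(\Lambda^2/L)$. This proves (12).

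Put $\Pi'=P\Pi$, $G'=PG$ and $S=(1-G'V)^{-1}$, so that $\|S\|\le2$. Split the unknown in $PX$ into its resonant part $z$ and its nonresonant part $w$. The equation $P(\mathcal L-V)(z+w)=g$ is equivalent to
$$w=SG'(g+Vz),\qquad(\mathcal L-\Pi'V-\Pi'VSG'V)z=\Pi'g+\Pi'VSG'g .$$
Since $\Pi'X$ carries the $\ell^1$ norm, (12) shows that the operator acting on $z$ is $\mathcal L-M+O(\Lambda^{-10})$. Its inverse has norm at most $2\Lambda^5$. Thus $\|z+w\|\le C\Lambda^5\|g\|$. ∎

**Lemma 8.** *Let $(\lambda_*,u_*)\in\mathcal A(N,\rho)$. Let $Y$ be the span of the singular modes with $|l|\le N$, let $\Pi_Y$ be the projection onto $Y$, and let $P=P_N-\Pi_Y$.*

*For complex $\lambda$ and $y\in Y$ with $|\lambda-\lambda_*|\le\Lambda^{-14}N^{-2}$ and $\|y\|\le\Lambda^{-14}$, there is a unique $w\in PX$ with $\|w\|\le\Lambda^{-7}$ such that $\phi(\lambda,y)=u_*+y+w$ solves $P\mathcal F_\lambda(\phi)=0$. The map $\phi$ is holomorphic, and real for real arguments.*

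*Suppose moreover that $(\lambda,u)\in\mathcal A(N,\rho)$, with $\lambda$ in this disc and $\|u-u_*\|\le\Lambda^{-17}$. Then $\phi=\phi(\lambda,\Pi_Y(u-u_*))$ satisfies*
$$\|u-\phi\|\le\Lambda^7\rho,\qquad\|\Pi_Y\mathcal F_\lambda(\phi)\|\le\Lambda^7\rho. \tag{13}$$

*Proof.* The equation is
$$P(\mathcal L_{\lambda_*}-V)w=P\big[-\mathcal F_{\lambda_*}(u_*)+(\lambda-\lambda_*)\partial_t^2\phi+Vy+\big(f(\phi)-f(u_*)-V(y+w)\big)\big].$$
On the ball $\|w\|\le\Lambda^{-7}$, the right side is $O(\Lambda^{-14})$ and has Lipschitz constant $O(\Lambda^{-7})$ in $w$. By Lemma 7 we obtain a $\frac12$-contraction of that ball.

The contraction moves $P(u-u_*)$ by at most $3\Lambda^6\rho$, so $\|u-\phi\|\le6\Lambda^6\rho$. Finally, $\Pi_Y\mathcal F_\lambda(\phi)=\Pi_Y\mathcal F_\lambda(u)+\Pi_Y(f(u)-f(\phi))$. ∎

**Proposition 9.** *(a) The points $(\lambda,E(u))$ with $(\lambda,u)\in\mathcal A(N,\rho)$ lie in a Borel set $W(N,\rho)\subset\mathbb R^2$ of area at most $BN^2\rho$. Its fibre over each $\lambda$ is a union of at most $B$ intervals.*

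*(b) For each $\lambda$, the values $\Phi_\lambda(u)$ with $(\lambda,u)\in\mathcal A(N,\rho)$ lie in at most $B$ intervals of total length at most $B\rho$.*

*Proof.* Partition $J$ into at most $\Lambda^{30}N^2$ intervals of length at most $\Lambda^{-30}N^{-2}$. Consider one of them, and use the operators $\Pi,G$ of one good point in it.

Every pair in $\mathcal A(N,\rho)$ over this interval satisfies $u=\Pi u+GP_Nf(u)+O(\Lambda^{-27})$ and $\|P_L^\perp u\|\le\Lambda^{-98}$. For any two such pairs, therefore,
$$\|u-\tilde u\|\le2\|P_L\Pi(u-\tilde u)\|+C\Lambda^{-27}.$$
The range of $P_L\Pi$ has dimension at most $\Lambda^{4/5}$. So these pairs split into at most $B_1$ classes of diameter at most $\Lambda^{-17}$ in $u$. Here and below, $B_1$ denotes a quantity of the form $\Lambda^{C\Lambda^{4/5}}$.

In each class choose $(\lambda_*,u_*)$ and apply Lemma 8. The function $\Phi_\lambda(\phi(\lambda,y))$ is holomorphic. It is bounded by $C$, because $\mathcal L_\lambda\phi=Pf(\phi)+\mathcal L_\lambda\Pi_Y\phi$. Since $P\mathcal F_\lambda(\phi)=0$, its $y$-gradient is $\Pi_Y\mathcal F_\lambda(\phi)$ and its $\lambda$-derivative is $E(\phi)$.

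Write $\lambda=\lambda_*+\Lambda^{-16}N^{-2}s$ and $y=\Lambda^{-16}\xi$, using real orthonormal coordinates on $Y$. Let $g(s,\xi)$ be the Taylor polynomial of degree $\lceil\Lambda^3\rceil$ of this function. By Cauchy's estimates, the $C^1$ error on $|s|,|\xi|\le1$ is at most $\rho$. By (13), each $(\lambda,u)$ in the class gives a real point with $|s|,|\xi|\le1$ and
$$|\nabla_\xi g|\le2\rho,\qquad|\Phi_\lambda(u)-g|\le C\Lambda^7\rho,\qquad|E(u)-\Lambda^{16}N^2\partial_sg|\le C\Lambda^{16}N^2\rho .$$

Apply Lemma 6. The map $(s,e)\mapsto(\lambda,\Lambda^{16}N^2e)$ preserves area. After thickening the fibres by $C\Lambda^{16}N^2\rho$, we get a set of area at most $B_1\rho$ with at most $B_1$ components per fibre. Restrict it to the given $\lambda$-interval, and take the union over all classes and intervals. Since $\Lambda^{30}B_1^2\le B$, this proves (a). The last assertion of Lemma 6 gives (b) in the same way. ∎

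## 5. Gaps in the high-frequency energy

For each integer $K\ge K_0$ put $N_1=\Lambda^{200}$, $N_2=K^{20}$, and
$$W^1=W(N_1,Br^2K^{-2}),\qquad W^2=W(N_2,r^3).$$
By Proposition 9 and Chebyshev's inequality,
$$\operatorname{meas}W^1_\lambda\le r^2K^{-1/3},\qquad\operatorname{meas}W^2_\lambda\le r^2K^{-1/3} \tag{14}$$
outside a set of $\lambda$ of measure at most $B^2N_1^2K^{-5/3}+BK^{41}r\le K^{-3/2}$.

**Define $J_*$** as the set of good $\lambda$ satisfying (14) for all integers $K\ge K_0$. Lemma 4 and $\sum_{K\ge K_0}K^{-3/2}\le\eta\Lambda_0^{-1/2}$ give (4).

Fix $\lambda\in J_*$. For $i\ge1$ set
$$H_i(z)=E\big(P^\perp_{k_i/2}U(z)\big)\ \ge\ \tfrac12|\partial_tz_i|^2 .$$

**Proposition 10.** *For every $i\ge1$ there is $\beta_i\in(r_i^2,2r_i^2)$ such that $|\mathcal R(z)|>r_i^4$ for all $z\in\mathcal B$ with $H_i(z)=\beta_i$.*

*Proof.* Work at the scale $K=k_i$. By (14), the $r^2/K$-neighbourhood of the difference set $W^2_\lambda-W^1_\lambda$ has measure at most $2Br^2K^{-1/3}+2B^2r^2/K<r^2$. Choose $\beta_i\in(r^2,2r^2)$ outside this neighbourhood.

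Suppose that $z\in\mathcal B$, $H_i(z)=\beta_i$ and $|\mathcal R(z)|\le r^4$. Let $u=U(z)$. By (6) at the scale $N_2$, $\|P_{N_2}\mathcal F(u)\|\le\Lambda r^4$. Lemma 5(a) and (10) give $(\lambda,P_{N_2}u)\in\mathcal A(N_2,r^3)$, and hence
$$\operatorname{dist}(E(u),W^2_\lambda)\le r^{48}. \tag{15}$$

*Step 1: the low frequencies form an approximate solution.* Write $z=z'+h$ with $z'=z_0+\dots+z_{i-1}$. By (8), $\|h\|\le5r/K$. Put
$$u_*=P_{K/2}U(z'),\qquad\kappa=\Lambda^4r^2K^{-2}.$$
By Taylor's formula, (3) and Lemma 5(b), we have $\|P_{K/2}(Q(z)-Q(z'))\|\le\kappa/2$ for $Q=U$ and $Q=\mathcal R$. Using Lemma 5(b) again, and (10), we get $(\lambda,u_*)\in\mathcal A(K/2,\kappa)$ and
$$\|P_{K/2}u-u_*\|\le\kappa,\qquad\|u-u_*\|\le11r/K,\qquad\|P^\perp_{K/2}f(u_*)\|\le2r^{50}. \tag{16}$$
From now on, $V$ and "singular" refer to $(\lambda,u_*)$.

*Step 2: no mode with $L<|l|\le K/2$ is singular.* Otherwise, by (11), no mode with $K/2<|l|\le N_2$ is singular. Let $P=P_{N_2}-P_{K/2}$. Then $u-u_*=Pu+O(\kappa)$. Expanding $P\mathcal F(u)$ at $u_*$ and using (16) gives $P(\mathcal L-V)Pu=O(\kappa)$.

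Lemma 7 yields $\|Pu\|\le C\Lambda^6\kappa$. Hence $H_i(z)\le CN_2^2\Lambda^{12}\kappa^2+r^{48}<r^2$, a contradiction.

*Step 3: $u_*$ is concentrated on $|l|\le N_1$.* Apply Lemma 8 at $(\lambda,u_*)$ with $N=K/2$. By Step 2, $Y\subset P_LX$. Let $\phi_0=\phi(\lambda,0)$ and $y_*=\Pi_Yu_*$. Then $\|\phi_0-u_*\|\le\Lambda^7\kappa$.

By uniqueness and translation invariance,
$$\tau_s\phi_0=\phi(\lambda,\tau_sy_*-y_*)$$
for small real $s$. Both sides are holomorphic for $|s|\le\Lambda^{-115}$, and there the right side has norm at most $1$. Taking $s=\pm\mathrm i\Lambda^{-115}$ gives $\|P_{N_1}^\perp\phi_0\|\le2\exp(-\Lambda^{85})\le\kappa$.

So $u_1=P_{N_1}u_*$ satisfies $\|u_*-u_1\|\le2\Lambda^7\kappa$. By (10), $(\lambda,u_1)\in\mathcal A(N_1,Br^2K^{-2})$. Thus $E(u_1)\in W^1_\lambda$.

*Step 4.* Put $\Delta=P_{K/2}u-u_1$, so that $\|\Delta\|\le3\Lambda^7\kappa$. Then
$$|E(P_{K/2}u)-E(u_1)|=\big|E(\Delta)-\langle\partial_t^2u_1,\Delta\rangle\big|\le K^2\|\Delta\|^2+2N_1^2\|\Delta\|\le\frac{r^2}{2K}.$$
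Together with (15), this puts $\beta_i=E(u)-E(P_{K/2}u)$ within $r^2/K$ of $W^2_\lambda-W^1_\lambda$. That contradicts the choice of $\beta_i$. ∎

## 6. Proof of Theorem 3

### Facts about the Conley index

A compact set $\mathcal N$ is *isolating* for a local flow on a finite-dimensional space if no full orbit in $\mathcal N$ meets $\partial\mathcal N$. Call it *essential* if, in addition, an index pair has nonzero rational Čech cohomology. We use the following facts; see [Co, Sa] for the first three.

* **(C1)** For a gradient flow, an essential set contains a critical point.
* **(C2)** Being essential is preserved by a homotopy of flows throughout which $\mathcal N$ is isolating.
* **(C3)** If an essential set for a gradient flow is cut along finitely many noncritical levels, then one of the pieces is essential. This follows from the attractor–repeller exact sequence.
* **(C4)** Let $\mathcal N$ be isolating for a flow that commutes with an orthogonal circle action with fixed subspace $Z'$. If $\mathcal N\cap Z'$ is essential for the restricted flow, then $\mathcal N$ is essential.

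To justify (C4), note that small rotations keep the maximal flow-invariant subset of $\mathcal N$ inside $\mathcal N$. That subset is therefore invariant under the circle. It has a compact index pair $(\mathcal N',\mathcal N'')$ invariant under the circle [Fl], whose intersection with $Z'$ is an index pair for the restricted flow. Now apply the Smith–Borel inequality [Br, Chapter III, §10]:
$$\dim\check H^*(\mathcal N'\cap Z',\mathcal N''\cap Z';\mathbb Q)\le\dim\check H^*(\mathcal N',\mathcal N'';\mathbb Q).$$

### Isolating neighbourhoods

Fix $\lambda\in J_*$ and assume (MP). Let $\Psi_\nu$ be the restriction of $\varsigma\Psi$ to the real space $Z^\nu$. Its Hessian is symmetric and, by (3), has eigenvalues in $[-1,1]$. Define
$$\mathcal D_\nu=\{z\in\mathcal B\cap Z^\nu:H_i(z)\le\beta_i\text{ for }1\le i\le\nu\},\qquad\mathcal N_\nu[a,b]=\mathcal D_\nu\cap\{a\le\Psi_\nu\le b\}.$$
Lemma 5(b) shows that $\mathcal D_\nu\cap Z^{\nu-1}=\mathcal D_{\nu-1}$, and that
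$$\|\varsigma\mathcal R(z)-\nabla\Psi_\nu(z)\|\le r_{\nu+1}^{50}\qquad(z\in\mathcal D_\nu). \tag{17}$$

Let $\nu\ge1$. We claim that
$$|\nabla\Psi_\nu|\ge r_\nu^4/2\qquad\text{on }\partial\mathcal D_\nu\cap\{\Psi_\nu\le3c/2\}. \tag{18}$$
On $\mathcal D_\nu$ the inequalities $|\partial_tz_i|\le2r_i$ are strict, since $\beta_i<2r_i^2$. So at a boundary point, either $H_i=\beta_i$ for some $i$, or $|\partial_tz_0|=R/2$. In the first case use Proposition 10 and (17). In the second, use (MP) at $z_0$, together with $\|z-z_0\|\le r_1\ll\eta^4$.

Next let
$$\Sigma_\nu=\{\Psi_\nu(z):z\in\mathcal D_\nu,\ |\nabla\Psi_\nu(z)|\le r_\nu^{20}\},$$
and let $\Sigma_\nu^+$ be its closed $r_\nu^{20}$-neighbourhood. Take $K=k_\nu$ and $z$ as in this definition. By (17), (6), (10) and Lemma 5(a), we have $(\lambda,P_{N_2}U(z))\in\mathcal A(N_2,2\Lambda r^{20})$. The truncation changes $\Phi$ by $O(r^{24})$. So Proposition 9(b) gives
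$$\operatorname{meas}\Sigma_\nu^+\le k_\nu r_\nu^{20}. \tag{19}$$

Call an interval $[a,b]\subset[c/2,3c/2]$ *$\nu$-admissible* if $b-a\le r_\nu^9$ and $a,b\notin\Sigma_\nu^+$.

**Lemma 11.** *If $[a,b]$ is $\nu$-admissible and $\mathcal N_{\nu-1}[a,b]$ is essential for $-\nabla\Psi_{\nu-1}$, then $\mathcal N_\nu[a,b]$ is essential for $-\nabla\Psi_\nu$.*

*Proof.* Put $K=k_\nu$ and $\mathcal N=\mathcal N_\nu[a,b]$. We first show that $\mathcal N$ is isolating for every smooth vector field within $r^{50}$ of $-\nabla\Psi_\nu$ on $\mathcal N$.

Along a full orbit in $\mathcal N$, the function $\gamma(t)=|\nabla\Psi_\nu|$ satisfies
$$\tfrac d{dt}\Psi_\nu\le-\gamma^2+r^{50}\gamma,\qquad|\dot\gamma|\le\gamma+r^{50}.$$
On the levels $a$ and $b$ we have $\gamma>r^{20}$. So $\Psi_\nu$ strictly decreases there, and the orbit cannot meet these levels. If the orbit meets $\partial\mathcal D_\nu$, then (18) gives $\gamma\ge r^4/8$ for one unit of time. Then $\Psi_\nu$ drops by at least $r^8/128>b-a$, which is impossible.

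Write $z=z'+h\in Z^{\nu-1}\oplus Z_\nu$. The circle acts by $z\mapsto z'+\tau_sh$, with fixed subspace $Z^{\nu-1}$. Let $\overline\Psi$ be the average of $\Psi_\nu$ under this action. The function
$$s\mapsto\Psi(z'+\tau_sh)=\Psi(\tau_{-s}z'+h)$$
has period $2\pi/K$. For $z\in\mathcal D_\nu$, Lemma 5(b) shows that the right side is holomorphic and bounded by $1$ on $|\operatorname{Im}s|\le\sigma=100\Lambda^2/K$.

The same holds for complex $z\in Z^\nu$ within $r^2$ of $\mathcal D_\nu$. Indeed, by (7), on this strip $\tau_s$ has norm at most $r^{-600\theta}\le r^{-1}$ on $Z^{\nu-1}$.

For real $s$, the function therefore differs from its mean by at most $3e^{-\sigma K}=3r^{100}$. Cauchy's estimate in $z$ gives $|\nabla(\overline\Psi-\Psi_\nu)|\le r^{50}$ on $\mathcal D_\nu$.

Thus $\mathcal N$ is isolating along the linear homotopy from $\overline\Psi$ to $\Psi_\nu$. Since $\overline\Psi=\Psi_{\nu-1}$ on the fixed subspace, (C4) and (C2) finish the proof. ∎

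### The induction

We construct nested $\nu$-admissible intervals $[a_\nu,b_\nu]$ for which $\mathcal N_{\nu-1}[a_\nu,b_\nu]$ is essential.

*The first interval.* By (19) and Sard's theorem, there is a $1$-admissible interval with $a_1<c<b_1$ whose endpoints are regular values of $\Psi_0$. By (MP), the strip $\{a_1\le I\le b_1\}$ is compact, and its critical points lie in the interior of $\mathcal D_0$.

The strip and its lower boundary form an index pair for $-\nabla I$, with cohomology $H^*(\{I\le b_1\},\{I\le a_1\})$. This is nonzero in degree one, because $0$ and $v^*$ can be joined in $\{I\le b_1\}$ but not in $\{I\le a_1\}$.

A full orbit in the strip approaches the critical set as $t\to-\infty$, so it starts in the interior of $\mathcal D_0$. It cannot reach $\partial\mathcal D_0$: during the unit of time before its first arrival, $I$ would drop by at least $\eta^8/9>r_1^9$. So $\mathcal N_0[a_1,b_1]$ isolates the same invariant set as the strip, and it is essential.

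*The inductive step.* Given $[a_\nu,b_\nu]$, Lemma 11 shows that $\mathcal N_\nu[a_\nu,b_\nu]$ is essential. It contains critical points, and their values lie in $(a_\nu+r_\nu^{20},\,b_\nu-r_\nu^{20})$. By (19),
$$\operatorname{meas}\Sigma_{\nu+1}^+<\min\big(r_\nu^{20},\ r_{\nu+1}^9/2\big).$$
So we can choose regular values $t_0<\dots<t_m$ of $\Psi_\nu$ outside $\Sigma_{\nu+1}^+$ such that
$$t_0\in(a_\nu,a_\nu+r_\nu^{20}),\qquad t_m\in(b_\nu-r_\nu^{20},b_\nu),\qquad t_{j+1}-t_j\le r_{\nu+1}^9 .$$
The pieces below $t_0$ and above $t_m$ contain no critical points. By (C1) and (C3), some $\mathcal N_\nu[t_j,t_{j+1}]$ is essential. We take $[t_j,t_{j+1}]$ as the next interval.

*The limit.* By (C1), each $\mathcal N_\nu[a_\nu,b_\nu]$ contains a critical point of $\Psi_\nu$. A subsequence of these points converges in the compact set $\mathcal B$ to some $z$. By (17), $\mathcal R(z)=0$. Also $|\varsigma\Psi(z)-c|\le r_1^9$ and $\|z-z_0\|\le r_1$.

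By Lemma 5(a), $u=U(z)$ is smooth in $t$ with values in $C[0,\pi]$. The equation $u_{xx}=\lambda u_{tt}+f(u)$ then gives $u\in C^\infty(\mathbb R;C^2[0,\pi])$. This proves Theorem 3. ∎

## 7. Verifying (MP)

For $\xi=\sum_{l\ne0}\xi_le_{l,|l|}\in\mathbb V$, possibly complex, put $\xi^{(n)}(t,x)=\xi(t,nx)$ and $|\xi|_1=|\xi_t|$. The map $\xi\mapsto\xi^{(n)}$ preserves $\|\cdot\|$, $|\cdot|$ and $|\cdot|_1$. We have $\|\xi\|\le2|\xi|_1$, and closed $|\cdot|_1$-balls are compact in $X$.

For a bounded multiplier $\Gamma$ that is even in $l$, and for small $v$, define
$$\mathcal G[\Gamma](v)=\langle F(u),1\rangle-\tfrac12\langle\Gamma f(u),f(u)\rangle,\qquad\text{where }u=v+\Gamma f(u).$$
Let $G^0$ be the multiplier equal to $0$ on basic modes and to $(n^2l^2-j^2)^{-1}$ elsewhere. By (2), it is bounded uniformly in $n$. Hence
$$\mathcal G_n(\xi)=\mathcal G[G^0](\xi^{(n)})$$
is holomorphic and bounded on a ball in the norm $\|\cdot\|$, with radius and bound independent of $n$. Let $\mathcal G_{n,m}$ be its homogeneous part of degree $m$. It vanishes for $m\le p$.

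**Lemma 12.** *Fix an integer $q\ge3$ and a real trigonometric polynomial $\xi^*\in\mathbb V$. There are constants $A,c_1,\epsilon_*>0$, depending only on $f,q,\xi^*$, with the following property. Assume (P) with $R=4A\eta^{1/(q-2)}$, and assume*
$$\frac{\eta+R^{p-1}}\theta\le\epsilon_*,\qquad\varsigma\mathcal G_{n,q}(\xi^*)\ge E(\xi^*)+1,\qquad\sup_{|\xi|_1\le1}|\mathcal G_{n,m}(\xi)|\le\eta\quad(m<q).$$
*Then (MP) holds for every $\lambda\in J$, at a level $c\ge c_1\delta^q$, where $\delta=|\lambda-n^2|^{1/(q-2)}$.*

*Proof.* Put $\varepsilon=|\lambda-n^2|$. On $Z_0$ we have $\Psi=\varsigma\varepsilon E-\mathcal G[G]$. The symbol of $G-G^0$ is at most $\varepsilon l^2/\theta^2$ in absolute value. Indeed:

* on nonbasic nonresonant modes it is at most $\varepsilon l^2/\theta$;
* on nonbasic resonant modes it is at most $1\le2\varepsilon l^2$;
* on basic nonresonant modes it is $1/(\varepsilon l^2)$, and there $\varepsilon l^2>\theta$.

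Let $\Gamma_s=G^0+s(G-G^0)$ and $u^s=v+\Gamma_sf(u^s)$, for $0\le s\le1$. Then
$$\partial_s\mathcal G[\Gamma_s](v)=\tfrac12\langle(G-G^0)f(u^s),f(u^s)\rangle .$$
Differentiating the equation for $u^s$ in $t$ gives $|u^s_t|\le2|v_t|$, since $\Gamma_s$ has $L^2$ norm at most $1/\theta$. Hence, for complex $v\in Z_0$ with $\|v\|<10R$,
$$|\mathcal G[G](v)-\mathcal G[G^0](v)|\le C\varepsilon\,(R^{p-1}/\theta)^2|v_t|^2 .$$

Put $I_0=E-\varsigma\mathcal G_{n,q}$. For complex $\xi$ with $\xi^{(n)}\in Z_0$ and $|\xi|_1\le5A$, it follows that
$$\delta^{-q}\varsigma\Psi(\delta\xi^{(n)})=I_0(\xi)+\mathcal E(\xi),\qquad\mathcal E=O_A\big(\delta+(R^{p-1}/\theta)^2\big). \tag{20}$$
By Cauchy's estimate, the same bound holds for $d\mathcal E$ on $|\xi|_1\le4A$. For small $\epsilon_*$ we also have $\xi^{*(n)}\in Z_0$.

Take a smooth cutoff $\chi$ equal to $1$ on $[0,3A]$ and to $0$ beyond $4A$. For real $\xi$ with $\xi^{(n)}\in Z_0$, define
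$$\hat I(\xi)=I_0(\xi)+\chi(|\xi|_1)\mathcal E(\xi)-(|\xi|_1-3A)_+^{q+1}.$$
This function tends to $-\infty$ at infinity. Take $A>|\xi^*|_1$, and $\epsilon_*$ small depending on $A$. Then $\hat I(\xi^*)\le0$.

Since $|\mathcal G_{n,q}(\xi)|\le C_q|\xi|_1^q$, the mountain-pass level of $\hat I$ between $0$ and $\xi^*$ lies in $[c_1,c_2]$. Here $c_1>0$ and $c_2=E(\xi^*)+1$ do not depend on $A$. As in [AR],
$$q\hat I(\xi)-d\hat I(\xi)\xi\ge\tfrac12|\xi|_1^2-1 .$$
For $A$ large, the conditions $\hat I(\xi)\le2c_2$ and $|\xi|_1\ge A$ therefore imply $|d\hat I(\xi)\xi|\ge|\xi|_1\ge|\xi|$. Hence $|\nabla\hat I(\xi)|\ge1$ at such points.

Set $I(\delta\xi^{(n)})=\delta^q\hat I(\xi)$. The set $\mathcal D_0$ corresponds to a $|\cdot|_1$-ball with radius in $[A,2A]$. Also $c_1\delta^q\ge c_1\eta^3\ge\eta^4$ and $\delta^{q-1}\ge\eta^2$. This proves (MP). ∎

## 8. Proofs of Theorems 1 and 2

**Lemma 13.** *For every $f$ satisfying (H), at least one of $\mathcal G_{1,p+1}$ and $\mathcal G_{1,2p}$ is nonzero.*

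*Proof.* Take $n=1$. Let $b=a_{2p-1}/(2p)$ and $\mathsf Q(g)=\langle G^0g,g\rangle$. Expanding the definition gives
$$\mathcal G_{1,p+1}(v)=\frac{\langle a_p,v^{p+1}\rangle}{p+1},\qquad\mathcal G_{1,2p}(v)=\langle b,v^{2p}\rangle+\tfrac12\mathsf Q(a_pv^p).$$
Since $G^0$ is compact on $L^2$, the form $\mathsf Q$ is weakly sequentially continuous.

Suppose $\mathcal G_{1,2p}=0$. For a real continuous $2\pi$-periodic function $\psi$, write $\psi_\pm=\psi(t\pm x)$. By density, the second expression above vanishes at $v=\chi_+-\chi_-$ for every such function $\chi$.

Take $\chi(s)=\psi(s)g(Ns)$, with $g$ continuous and $2\pi$-periodic, and let the integer $N$ tend to infinity. If $\gamma_k$ is the mean of $g^k$, then weakly in $L^2$,
$$v^m\rightharpoonup\sum_{k=0}^m(-1)^k\binom mk\gamma_{m-k}\gamma_k\,\psi_+^{m-k}\psi_-^k .$$
For each $\psi$ we obtain a polynomial relation among $\gamma_1,\dots,\gamma_{2p}$.

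The map $g\mapsto(\gamma_1,\dots,\gamma_{2p})$ is a submersion at any nonconstant $g$, because $1,g,\dots,g^{2p-1}$ are linearly independent. So all coefficients of the polynomial vanish.

Define the symmetric form $\mathsf B(\psi,\varphi)=\langle b,\psi_+\varphi_-+\varphi_+\psi_-\rangle$. The coefficient of $\gamma_1\gamma_{2p-1}$ gives $\mathsf B(\psi^{2p-1},\psi)=0$. Taking $\psi=1$ shows that $\int b=0$, and hence that $\mathsf B(1,\cdot)=0$. Taking $\psi=1+s\varphi$ and reading off the $s^2$ term then gives $\mathsf B(\varphi,\varphi)=0$ for all $\varphi$.

The coefficient of $\gamma_p^2$ now gives
$$\mathsf Q\big(a_p(\psi_+^p+(-1)^p\psi_-^p)\big)=0\qquad\text{for all }\psi .$$

If $p$ is even, take $\psi=1$. The symbol of $G^0$ at $l=0$ is $-j^{-2}<0$. So $a_p=0$, a contradiction.

If $p$ is odd, take $\psi(s)=(\sin s)^{1/p}$. Then $\mathsf Q(a_p\cos t\sin x)=0$. The symbol at $l=\pm1$ is negative for all $j\ge2$, so $a_p\sin x$ is a multiple of $\sin x$. Thus $a_p$ is a nonzero constant, and $\mathcal G_{1,p+1}\ne0$. ∎

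**Proof of Theorem 1.** Let $q$ be the least degree with $\mathcal G_{1,q}\ne0$, and put $\mathcal G=\mathcal G_{1,q}$. By Lemma 13, $p+1\le q\le2p$. By density and homogeneity, there is a real trigonometric polynomial $\xi^*\in\mathbb V$ with $\varsigma\mathcal G(\xi^*)\ge E(\xi^*)+1$. Take
$$n=1,\qquad R=4A\eta^{1/(q-2)},\qquad\theta=\eta^{0.46},\qquad\Lambda_0=\eta^{-0.36}.$$
Since $q\le2p$, we have $R^{p-1}=O(\eta^{1/2})=o(\theta)$. Also $\theta/\eta=\Lambda_0^{3/2}$. So (P) and the hypotheses of Lemma 12 hold for small $\eta$.

Theorem 3 gives a solution for every $\varepsilon\in[\eta,2\eta]$ outside a set of measure at most $C\eta(\eta^{0.10}+\eta^{0.18})$. Taking the union over small dyadic $\eta$ defines $\mathcal C$.

It remains to describe the profile. Let $\xi_\varepsilon=z_0/\delta$, so that $|\xi_\varepsilon|_1\le2A$. Since $K_0^{-1}$ is smaller than any power of $\eta$,
$$\|U(z)-z_0\|\le K_0^{-1}+CR^p/\theta=o(\delta).$$
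By (20), $I_0(\xi_\varepsilon)\ge c_1-o(1)$, and the restriction of $dI_0(\xi_\varepsilon)$ to $Z_0$ tends to zero. Evaluating $I_0-\frac12dI_0(\xi)\xi$ at $\xi_\varepsilon$ gives $(\frac q2-1)\varsigma\mathcal G(\xi_\varepsilon)\ge c_1-o(1)$.

The spaces $Z_0$ exhaust the basic modes as $\varepsilon\to0$. So every limit point of $\xi_\varepsilon$ in $X$ belongs to
$$\big\{\xi\in\mathbb V:\ dI_0(\xi)=0,\ \ |\xi|_1\le2A,\ \ (\tfrac q2-1)\varsigma\mathcal G(\xi)\ge c_1\big\}.$$
This set is compact in $X$ and does not contain $0$. ∎

For Theorem 2 we let $n\to\infty$. This limit is used for particular nonlinearities in [BB3, BaB].

**Lemma 14.** *For each $m$, $\mathcal G_{n,m}$ converges uniformly on $|\xi|_1\le1$ to a polynomial $\mathcal G_{\infty,m}$. Under the hypothesis of Theorem 2, some $\mathcal G_{\infty,m}$ is nonzero.*

*Proof.* Regard a small $\xi$ as a function of $(t,y)\in(\mathbb R/2\pi\mathbb Z)^2$, and let $[\,\cdot\,]$ be the mean in $(t,y)$. Let $u^n=\xi^{(n)}+w^n$, where $w^n=G^0f(u^n)$.

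By (2), the nonzero time frequencies of $w^n$ have total norm $O(n^{-1/2})$. The time mean of $w^n$ vanishes at $0,\pi$, and its second derivative is the time mean of $f(u^n)$. It is thus bounded in $C^2$. By the Riemann–Lebesgue lemma, each of its limit points is a small solution of
$$w''(x)=[f(x,\xi+w(x))],\qquad w(0)=w(\pi)=0 .$$
This solution is unique, by contraction. Hence
$$\mathcal G_n(\xi)\to\mathcal G_\infty(\xi)=\frac2\pi\int_0^\pi\Big([F(x,\xi+w(x))]+\tfrac12w'(x)^2\Big)dx .$$
The $\mathcal G_n$ are holomorphic and uniformly bounded. So their homogeneous parts converge uniformly on sets that are compact in $X$, in particular on $|\xi|_1\le1$.

Since $\xi$ is odd in $y$, its odd moments vanish. If $f$ is odd in $u$, then $w=0$ and
$$\mathcal G_\infty(\xi)=\frac2\pi\sum_{k\text{ odd}}\frac{[\xi^{k+1}]}{k+1}\int_0^\pi a_k\,dx ,$$
which is nonzero by hypothesis.

Otherwise, let $k$ be the least even index with $a_k\not\equiv0$. Let $g$ solve $g''=a_k$, $g(0)=g(\pi)=0$. Then $w=[\xi^k]g+O(\|\xi\|^{k+1})$, so for some constant $\alpha$,
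$$\mathcal G_{\infty,2k}(\xi)=\alpha[\xi^{2k}]-\Big(\frac1\pi\int_0^\pi g'^2\,dx\Big)[\xi^k]^2 .$$
This is not identically zero, because the positive ratio $[\xi^k]^2/[\xi^{2k}]$ is not constant. Indeed, by Cauchy–Schwarz it is arbitrarily small for $\xi=\chi(t+y)-\chi(t-y)$ with $\chi$ a narrow bump. ∎

**Proof of Theorem 2.** Let $q\ge3$ be the least degree with $\mathcal G_{\infty,q}\ne0$. Choose a sign $\varsigma$ and a real trigonometric polynomial $\xi^*\in\mathbb V$ with $\varsigma\mathcal G_{\infty,q}(\xi^*)\ge E(\xi^*)+2$.

Take $\theta=\theta_*$. Fix any sufficiently small $\eta$, and put $R=4A\eta^{1/(q-2)}$. Then fix $K_0$ so large that (P) holds and $C\Lambda_0^{-1/2}\le\frac14$ in (4).

For all $n\ge n_0(\eta)$, Lemma 14 gives the hypotheses of Lemma 12, and (4) gives $\operatorname{meas}J_*\ge\eta/2$. So for these $n$ there is a Borel set
$$\mathcal C_n\subset[n-1/n,\,n+1/n],\qquad\operatorname{meas}\mathcal C_n\ge\frac\eta{8n},$$
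such that for each $\Omega\in\mathcal C_n$, equation (1) has a nonstationary solution of period $2\pi/\Omega$ bounded by $3R$. Let
$$\mathcal S_\eta=\bigcup_{n\ge n_0}\ \bigcup_{m\ge1}m^{-1}\mathcal C_n .$$
For each $\omega\in\mathcal S_\eta$, one of these solutions has $2\pi/\omega$ as a period.

We show that $\mathcal S_\eta$ has full measure in $(0,\infty)$, by a density argument in the manner of Cassels [Ca]. Let $\omega>0$ be irrational. By Dirichlet's theorem, there are fractions $n/m$ with $m\to\infty$ and $|\omega-n/m|\le m^{-2}$. The set $m^{-1}\mathcal C_n$ lies within $C_\omega m^{-2}$ of $\omega$, and has measure at least $c_\omega\eta m^{-2}$.

So $\omega$ is not a density point of the complement of $\mathcal S_\eta$. By Lebesgue's density theorem, that complement is null.

Finally, intersect the sets $\mathcal S_\eta$ along a sequence $\eta\to0$. Since $R\to0$, this proves the theorem. ∎

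## References

[AR] A. Ambrosetti, P. Rabinowitz, *Dual variational methods in critical point theory and applications*, J. Funct. Anal. 14 (1973).

[BaB] P. Baldi, M. Berti, *Periodic solutions of nonlinear wave equations for asymptotically full measure sets of frequencies*, Rend. Lincei Mat. Appl. 17 (2006), 257–277.

[BP] D. Bambusi, S. Paleari, *Families of periodic solutions of resonant PDEs*, J. Nonlinear Sci. 11 (2001).

[BPR] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[BB1] M. Berti, P. Bolle, *Periodic solutions of nonlinear wave equations with general nonlinearities*, Comm. Math. Phys. 243 (2003).

[BB2] M. Berti, P. Bolle, *Bifurcation of free vibrations for completely resonant wave equations*, arXiv:math/0409052.

[BB3] M. Berti, P. Bolle, *Cantor families of periodic solutions for completely resonant nonlinear wave equations*, Duke Math. J. 134 (2006).

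[BB4] M. Berti, P. Bolle, *Cantor families of periodic solutions for wave equations via a variational principle*, Adv. Math. 217 (2008), 1671–1727.

[BB5] M. Berti, P. Bolle, *Cantor families of periodic solutions of wave equations with $C^k$ nonlinearities*, NoDEA 15 (2008).

[Br] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[Ca] J. W. S. Cassels, *Some metrical theorems in Diophantine approximation I*, Proc. Cambridge Philos. Soc. 46 (1950).

[Co] C. Conley, *Isolated Invariant Sets and the Morse Index*, CBMS 38, AMS, 1978.

[CW] W. Craig, C. E. Wayne, *Newton's method and periodic solutions of nonlinear wave equations*, Comm. Pure Appl. Math. 46 (1993).

[Fl] A. Floer, *A refinement of the Conley index and an application to the stability of hyperbolic invariant sets*, Ergodic Theory Dynam. Systems 7 (1987).

[GMP] G. Gentile, V. Mastropietro, M. Procesi, *Periodic solutions for completely resonant nonlinear wave equations with Dirichlet boundary conditions*, Comm. Math. Phys. 256 (2005).

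[Ra] P. Rabinowitz, *Free vibrations for a semilinear wave equation*, Comm. Pure Appl. Math. 31 (1978).

[Sa] D. Salamon, *Connected simple systems and the Conley index of isolated invariant sets*, Trans. Amer. Math. Soc. 291 (1985).

[Si] D. Silimbani, *Massive Cantor families of periodic solutions of resonant Klein–Gordon equation on $\mathbb S^3$*, arXiv:2409.14845.

[St] M. Struwe, *The existence of surfaces of constant mean curvature with free boundaries*, Acta Math. 160 (1988).

[Yo] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983).
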